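\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{dfn}{Definition}[subsection]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\begin{document}
\title{A Special Lagrangian Fibration of a Compact Ricci-flat Calabi-Yau Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact simply connected Calabi-Yau threefold which is fibered over $S^3$ by Special Lagrangian cycles for its Ricci-flat metric. The metric has holonomy $SU(3)$, the generic fiber is a smooth torus, and the fibration is defined on the whole manifold. The main step is a stability theorem for the product of a nodal elliptic fibration with a circle fibration, under perturbations which keep only a symmetry of order three.
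\end{abstract}

\section{Introduction}

Let $X$ be a complex threefold with a Ricci-flat K\"ahler form $\omega$ and a suitably normalized holomorphic volume form $\Omega$. Harvey and Lawson \cite{HL} showed that $\Re\Omega$ is a calibration. The submanifolds it calibrates are those on which $\omega$ and $\Im\Omega$ vanish, and they are called Special Lagrangian (SLag). Strominger, Yau and Zaslow \cite{SYZ} proposed that threefolds with mirrors are fibered by SLag tori, some of them singular.

Such fibrations exist on flat tori, on products of a K3 surface with an elliptic curve, and on quotients of these. For holonomy $SU(3)$ the known results either change the metric or leave out part of the manifold. Gross and Wilson \cite{GW1} fibered Borcea-Voisin threefolds for a degenerate metric. Goldstein \cite{Go} fibered one of them for a smooth K\"ahler metric which is a product near the singular fibers. He conjectured that fibrations survive when the metric is deformed, in particular to the Ricci-flat one. For Ricci-flat metrics, Lu \cite{Lu} found a large open family of tori on the same threefold. Li \cite{Li}, using a theorem of Blum and Liu, fibers a subset of almost full volume in every polarized maximal degeneration. Global calibrated fibrations are also known on non-compact surfaces \cite{CJL}, and in exceptional holonomy when the fibers have isolated conical singularities \cite{En}.

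The difficulty for threefolds was explained by Joyce \cite{J1}. The product of a nodal curve with a circle is unstable. After a perturbation one expects a fibration which is only piecewise smooth, with singular fibers in codimension one. Joyce established this picture for circle-invariant fibrations of open sets in $\C^3$ \cite{J2}, but a compact manifold with holonomy $SU(3)$ has no circle of isometries. As far as we know, the following is the first SLag fibration of such a manifold.

\begin{thm}\label{main}
There are a compact simply connected Calabi-Yau threefold $(X,\omega,\Omega)$, with $\omega$ Ricci-flat of holonomy $SU(3)$, and a continuous surjection $F:X\to S^3$ with the following properties.

1) Every fiber is a SLag integral cycle of multiplicity one.

2) Outside a closed subset of eight disjoint annuli in $S^3$, the map $F$ is a smooth bundle of SLag 3-tori.

3) Each remaining fiber is a 3-torus in which a closed family of parallel circles is collapsed to points. It is smooth away from these points. Its tangent cones at them are Harvey-Lawson $T^2$-cones or unions of two planes.
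\end{thm}

The plan of the paper is as follows.

In section 2 we collect three facts about circle-invariant SLag cycles in $\C^3$. These cycles arise as blow-up limits of our fibers.

In section 3 we prove the stability theorem, which is stated in section 3.1. A symmetry of order three forces the fibers to be asymptotically circle-invariant at small scales. In section 3.2 we prove estimates for harmonic functions which hold across arbitrarily many scales. In section 3.3 we use them to show that a torus stays smooth as long as its vanishing cycle has non-zero action. In section 3.4 we show that its harmonic 1-forms have no zeros. In section 3.5 we let the action tend to zero from both sides, prove that the two limits agree, and show that every point lies on exactly one fiber.

In section 4 we build $X$ from two copies of the Hesse pencil of cubics and prove Theorem \ref{main}. The manifold $X$ is diffeomorphic to the threefold of \cite{Lu} and \cite{Go}.

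Several questions remain. Our metrics have a long neck and are invariant under $\Z_3^3$. We do not treat their non-symmetric deformations, nor the particular complex structure and K\"ahler classes of \cite{Go}. We also do not decide which of the singularities allowed in 3) occur.

\section{Circle-invariant Special Lagrangians in $\C^3$}

We use the notation
\[ z_1z_2=v+iy,\quad z_3=x+iu,\quad \rho^2=|z_1|^2+|z_2|^2,\quad \mu=\tfrac12(|z_1|^2-|z_2|^2). \]
The vector field $V=(iz_1,-iz_2,0)$ has length $\rho$. It generates a circle action with moment map $\mu$ and fixed set $E=\{\rho=0\}$, and $\Z_3$ will denote the subgroup of order three. On any SLag submanifold
\begin{equation}\label{flat}
\Delta\mu=0,\qquad \Delta\rho^2=4,\qquad \Delta|z|^2=6 .
\end{equation}
For monotonicity, compactness, Allard's theorem and the Michael-Simon Sobolev inequality we refer to \cite{Si1}.

By an {\em invariant cycle} we mean a non-zero SLag integral current without boundary which is invariant under the circle and lies in one level of $\mu$. Away from $E$ the quotient of this level has coordinates $x,y,u,v$, and the SLag condition becomes the vanishing of
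\[ dx\wedge du+\rho^{-2}dv\wedge dy\quad\hbox{and}\quad dv\wedge dx-dy\wedge du .\]
The planes on which both forms vanish are the complex lines of an almost complex structure. An integral cycle with complex tangent planes is a locally finite sum of pseudoholomorphic curves \cite{RT}, and this applies to the quotient of an invariant cycle. The {\em vertical} planes, on which $x$ and $y$ are constant, are pseudoholomorphic. A graph over the $(x,y)$-plane is pseudoholomorphic when it satisfies Joyce's equations \cite{J2}
\begin{equation}\label{joyce}
u_x=v_y,\qquad v_x=-\rho^2u_y .
\end{equation}
On such a graph an invariant function $h$ is harmonic when
\begin{equation}\label{harm}
h_{xx}+(\rho^2h_y)_y=0 .
\end{equation}

The invariant planes through $0$ are $\{\mu=0,\ z_1z_2\in ie^{-i\phi}\R_+,\ z_3\in e^{i\phi}\R\}$. Those which are not vertical are
\[ P_\pm(m)=\{\mu=0,\ u=mx,\ v=my,\ \pm y\ge0\}. \]
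We write $P(m_+,m_-)=P_+(m_+)\cup P_-(m_-)$ and $P=P(0,0)$, and call $m_\pm$ the slopes. The Harvey-Lawson cones
\[ H^\pm=\{|z_1|=|z_2|=|z_3|,\ \pm z_1z_2z_3\ge0\} \]
have density $\pi/\sqrt3$. Invariant cones were studied by Haskins \cite{Ha} and Joyce \cite{J2}. We need only the following.

\begin{lem}\label{cones}
An invariant cone of density less than $9/4$ is a plane, a sum of two planes, or one of $H^\pm$.
\end{lem}
{\bf Proof}: A SLag plane is closed under the conjugate of the cross product. So the link is tangent to $\overline{z\times V}$, and its quotient is a sum of trajectories of
\[ z_3'=2i\,\overline{z_1z_2},\qquad (z_1z_2)'=-is\,\overline{z_3},\qquad s=\rho^2=1-|z_3|^2 .\]
The quantity $J=2\Re(z_1z_2z_3)$ is constant, and $s'^2=4p(s)$ with $p(s)=s^2(1-s)-J^2$. Also $(\arg z_1z_2)'=-2J/s$ and $(\arg z_3)'=J/(1-s)$, and area is swept out at the rate $2\pi s$. The case $J=0$ gives planes, and constant $s$ gives $H^\pm$.

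Otherwise $p=(s-s_1)(s_2-s)(s+m)$, where $0<m<s_1<s_2<1$, $s_1+s_2=1+m$ and
\[ J^2=s_1s_2m=(1-s_1)(1-s_2)(1+m). \]
Since $J\ne0$, the argument of $z_1z_2z_3$ is periodic. So in one period $z_3$ turns through the angle
\[ \int_{s_1}^{s_2}\frac{|J|\,ds}{(1-s)\sqrt p}=\int_{s_1}^{s_2}\frac{2|J|\,ds}{s\sqrt p}. \]
Replacing the factor $s+m$ of $p$ by $1+m$ on the left and by $2m$ on the right, we see that this angle lies strictly between $\pi$ and $\sqrt2\pi$. Hence a closed trajectory has at least three periods. Each period has area $2\pi\int s\,ds/\sqrt p>\pi^2$, so the density exceeds $3\pi/4>9/4$. Q.E.D.

\begin{lem}\label{graph}
Let $M$ be an invariant cycle whose tangent cones at infinity all have the form $H^\pm$ or $P(m_+,m_-)$. Then $M-E$ is smooth of multiplicity one, and its quotient is a graph over an open set containing $\{y\neq0\}$. Either $M-E$ is connected or $M$ is a union of two planes.
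\end{lem}
{\bf Proof}: On the quotient of each of these cones, $(x,y)$ is a homeomorphism onto $\R^2$. So $(x,y)$ is proper on $M$, which excludes vertical components. By Allard's theorem it has degree one over both half-planes. By positivity of intersections, each vertical plane with $y\ne0$ is met once and transversally. A vertical plane with $y=0$ has intersection number at most one away from $E$, because intersections persist in nearby planes.

If $M-E$ is disconnected, it consists of the two pieces $\pm y>0$. The boundary of each piece is a flat 2-cycle supported in a proper closed subset of the plane $E$, so it vanishes. Thus both pieces are cycles. Each has density one at infinity, so each is a plane. Q.E.D.

\begin{lem}\label{liou}
Let $M$ be as in Lemma \ref{graph} and put $R=(1+|z|^2)^{1/2}$. Let $f$ be a $\Z_3$-invariant harmonic function on a component of $M-E$, with mean zero on every orbit. If $|f|\le CR^{3+1/20}/\rho$, then $f=0$.
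\end{lem}
{\bf Proof}: Only Fourier modes $f_k$ with $|k|\ge3$ occur, and $\Delta|f_k|\ge9|f_k|/\rho^2$ where $f_k\ne0$. Let $B=R^t\rho^{-s}$, $A_1=\nabla\log\rho$ and $A_2=\nabla\log R$. By (\ref{flat}),
\[ \frac{\Delta B}{B}=-\frac{2s}{\rho^2}+\frac{3t}{R^2}+s(s+2)|A_1|^2+t(t-2)|A_2|^2-2st\langle A_1,A_2\rangle .\]
The ambient gradients give $|A_j|\le1/\rho$ and $|A_1-A_2|^2\le\rho^{-2}-R^{-2}$. For $s=1.1$ and $t=s+2$ the right side is therefore at most $(s+6)/\rho^2$. Raising $t$ to $3.2$ adds less than $1/\rho^2$. So $B=R^{3.2}\rho^{-1.1}$ satisfies $\Delta B<9B/\rho^2$. The ratio $|f_k|/B$ tends to zero as $\rho\to0$ or $R\to\infty$, and it cannot have a positive maximum. Q.E.D.

\medskip
We will also use the expansion of a $\Z_3$-invariant harmonic function of locally finite energy on $P(m_+,m_-)-E$ or $H^\pm-E$. In the first case the function extends smoothly to each plane. In the second case the link is a flat torus with eigenvalues $0,2,6,\dots$. In both cases the degrees which occur are $0$, $1$ and numbers $\ge2$. The terms of degree $0$ are locally constant. The terms of degree $1$ are a multiple of $x$ on each plane, or a combination of $x$ and $u$ on $H^\pm$. The function $\arg z_1$ is harmonic on all these cones.

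\section{Special Lagrangian tori near a nodal fiber}
\subsection{The stability theorem and admissible tori}

Let $U$ be a hyperk\"ahler 4-manifold with K\"ahler forms $\omega_1,\omega_2,\omega_3$. Let $f:U\to D$ be an elliptic fibration over a disc, holomorphic for the second complex structure. Assume that the only singular fiber is $f^{-1}(0)$, of type $I_1$, with node $o$. Let $\Z_3$ act on $U$ preserving $f$ and the $\omega_j$, with $o$ as its only fixed point. Let $E$ be a torus with coordinates $x\in\R/\Z$ and $u\in\R/\ell\Z$, and identify it with $o\times E$. For the product structure
\[ \omega_0=\omega_1+dx\wedge du,\qquad \Omega_0=(\omega_2+i\omega_3)\wedge(dx+i\,du) \]
the map $(f,u)$ is a SLag fibration of $U\times E$. We write $L_*$ for any of its singular fibers.

The normalization $\Sigma$ of $f^{-1}(0)$ is a sphere. We give it a holomorphic coordinate $e^{\tau+i\phi}$ for which $0$ and $\infty$ lie over $o$. On $\Sigma\times\R/\Z$, with the induced metric, let $\rho$ be the distance to the two circles over $o$. Choose points $p_0,p_\infty$ on these circles, with distance functions $d_0,d_\infty$, and solve $\Delta\Gamma=\delta_{p_0}-\delta_{p_\infty}$. We say that $U$ satisfies {\em condition $\star$} if there is a $C$ such that for all $p_0,p_\infty$
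\[ \partial_\tau\Gamma\ \ge\ C^{-1}\rho^2\,(d_0^{-3}+d_\infty^{-3}). \]
We will see in section 4 that this holds when $\Sigma$ is close to a surface of revolution.

\begin{thm}\label{local}
Suppose that $U$ satisfies $\star$, and let $D'$ be a smaller disc around $0$. Let $(\omega,\Omega)$ be a $\Z_3$-invariant Calabi-Yau structure on $U\times E$, sufficiently $C^\infty$-close to $(\omega_0,\Omega_0)$. Assume that $[\omega]=[\omega_0]$ and that $\Im\Omega$ has integral zero on a fiber.

Then the SLag tori obtained by perturbing the fibers near $\partial D'\times S^1$ extend to a continuous SLag fibration of the enclosed region over a solid torus. The singular fibers lie over a closed subset of an annulus and are as in Theorem \ref{main}. Elsewhere the fibration is a smooth torus bundle.
\end{thm}

The proof occupies the rest of section 3. By the equivariant Moser and Darboux theorems we may assume that $\omega=\omega_0$, and that near $E$ there are fixed coordinates as in section 2 in which $\omega$ and the $\Z_3$-action are standard. The tangent and normal bundles of $E$ are orthogonal and complex, because $\Z_3$ acts on them with different weights. After the flow of a small Hamiltonian quadratic in $z_1,z_2$, the Hermitian structure of the normal bundle is standard too. So on a SLag submanifold
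\begin{equation}\label{curved}
\Delta\mu=O(\rho),\qquad \Delta\rho^2=4+O(\rho),
\end{equation}
and the Lie derivative of the ambient metric along $V$ is $O(\rho)$. The two sheets of $L_*$ are $\Z_3$-invariant, so they are tangent along $E$ to the two planes of $P$. We extend $\rho$ to a positive function away from $E$.

On the cover where $u\in\R$ we fix an invariant primitive $\lambda$ of $\omega$. We take it equal near $E$ to $\lambda_0-u\,dx$, where $\lambda_0$ is the Liouville form of $\C^2$. With $\theta=\arg z_1$,
\begin{equation}\label{lam}
\lambda_0=\mu\,d\theta+\tfrac12|\zeta|^2d\arg\zeta,\qquad \zeta=z_2e^{i\theta}.
\end{equation}

We call a SLag cycle $L$ in the class of a fiber {\em near} if the structure is close to the product and $L$ is close as a current to some $L_*$. Then $L$ is smoothly close to $L_*$ away from $E$. The notation $L_i\to L_*$ includes convergence of the structures. For $e\in E$ let $\Theta(e,r)$ be the density ratio of $L$ in the ball of radius $r$ around $e$. Closeness of a rescaling $(L-e)/r$ to a cone is measured by the flat distance in the ball of radius $4$.

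Put $\kappa=1/40$. Fix $\eta$ so that a pair of invariant planes $\eta$-close to $P$ has the form $P(m_+,m_-)$ with $|m_\pm|<1$. The small constants $\epsilon$ and $R_1$ will be chosen in section 3.3.

\begin{dfn}
Let $L$ be a near, embedded, $\Z_3$-invariant SLag torus, with trivial action on $H^1(L)$. Let $2\pi a$ be the integral of $\lambda$ over a loop in $L$ close to an orbit of $V$ in $\{\rho=R_1\}$. We call $L$ admissible if $a\neq0$ and

(A1) $|\mu-a|\le\rho^{2+2\kappa}$ on $L\cap\{\rho\le R_1\}$;

(A2) if $r\le R_1$ and $\Theta(e,r)>2-\epsilon$, then $(L-e)/r$ is within $\eta$ of $P$.
\end{dfn}
By (A1) we have $|a|\le\rho^2$, so $L$ misses $E$. We give the arguments for $a>0$, where $|z_1|\ge\rho/2$ on $L$. For $a<0$ one uses $\theta=-\arg z_2$.

A {\em limit} will mean a non-zero limit of $(L_i-e_i)/r_i$, where the $L_i\to L_*$ are admissible and $r_i\to0$. Non-zero limits of rescalings of limits around points of $E$ are again limits.

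\begin{lem}\label{basic}
1) Every limit $M$ is an invariant cycle with density ratios at most $2$ to which Lemma \ref{graph} applies. Either $M-E$ is connected or $M$ is a translate of some $P(m_+,m_-)$.

2) If $L$ is admissible and near enough, then $(x,y,\theta)$ are global coordinates on $L\cap\{\rho\le R_1,\,|y|\le R_1^2/4\}$. At the scale $\rho$, both $L$ and these coordinates have uniformly bounded geometry, and
\begin{equation}\label{coord}
|\partial_x|\le C,\qquad |\partial_y|\le C/\rho,\qquad \partial_\theta=V+O(\rho^{1+2\kappa}).
\end{equation}
The induced metric $g$ differs from its $\theta$-average $\bar g$ by $O(\rho^{2\kappa})$, with all scale-invariant derivatives.

3) For small $r$ and $\psi$ supported in a ball of radius $r$ around a point of $E$,
\begin{equation}\label{theta}
\Big|\int_L\langle d\theta,d\psi\rangle\Big|\le Cr^{1/2}\|d\psi\|_{L^2},
\end{equation}
where $C$ is an absolute constant.
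\end{lem}
{\bf Proof}: 1) The density bound follows from monotonicity and $L_i\to L_*$. By (A1), $M$ lies in a level of $\mu$. Its tangent planes are Lagrangian, so they contain $V$, and hence $M$ is invariant.

A single plane $\{\mu=0,\dots\}$ of multiplicity one is not a limit. Otherwise Allard's theorem would make $L_i$ a $\Z_3$-invariant graph over it, and $L_i$ would meet $E$. So by Lemma \ref{cones} and (A2), every cone which is a limit is $H^\pm$ or $P(m_+,m_-)$, and Lemma \ref{graph} applies. If $M$ is a union of two planes then they meet $E$ in the same line, since otherwise a single plane would be a limit.

2) The local bounds follow from 1), Allard's theorem and compactness. So $(x,y,\theta)$ is a covering map. Its degree is one, as one sees at $|y|=R_1^2/4$, where $L$ is close to $L_*$. Schauder estimates, (A1) and (\ref{curved}) give $\nabla^k(\mu-a)=O(\rho^{2+2\kappa-k})$. The normal part of $V$ is $\pm J\nabla\mu$, and the remaining statements follow.

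3) Write $d\theta=V^\flat/\rho^2+\Xi$. In the flat metric $\Xi=(\lambda_0-\mu\rho^{-2}V^\flat)/|z_1|^2$ and $\mu=\lambda_0(V)$. As $V$ is almost tangent to $L$, the restrictions to $L$ satisfy
\[ |\Xi|\le C|\lambda_0|/\rho^2+O(\rho^{2\kappa-1}),\qquad d^*(V^\flat/\rho^2)=O(\rho^{2\kappa-2}). \]
Since $L$ is Lagrangian, $4|\lambda_0|^2=\rho^2(1-|\nabla\rho|^2)+O(\rho^3)$. So (\ref{curved}) gives, for $0<s\le2$ and small $\rho$,
\[ \Delta\log\rho^2=16|\lambda_0|^2/\rho^4+O(1/\rho),\qquad \Delta\rho^s\ge\tfrac12s^2\rho^{s-2}. \]
Integrate these against the square of a cutoff function. On the ball we get $\int\rho^{s-2}\le C_sr^{1+s}$, and then $\int|\Xi|^2\le Cr$. (Estimates of this kind go back to Simon \cite{Si2}.) Finally
\[ \int\rho^{2\kappa-2}|\psi|\le C\int|\psi|\,\Delta\rho^{2\kappa}\le C\int\rho^{2\kappa-1}|d\psi|\le Cr^{1/2+2\kappa}\|d\psi\|_{L^2}. \]
Q.E.D.

\subsection{Harmonic functions near a cone}

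In this section $L$ is admissible and near, $e\in E$, and $B_t$ is the part of $L$ within distance $t$ of $e$. All functions and forms are $\Z_3$-invariant. All radii are so small that (\ref{theta}) holds and $|g-\bar g|\le\rho^\kappa$. How small the radii must be, and how near $L$, may depend on $\epsilon$. The other constants do not.

Let $\alpha=c_0\,d\theta+dh$ with $c_0$ constant, and let $K_\alpha$ be a given bound for $|d^*\alpha|$, taken to be $0$ for harmonic forms. Put
\[ N(\alpha,t)^2=c_0^2+\min_{C\in\R}\,t^{-3}\!\int_{B_t}|h-C|^2+K_\alpha^2\,t^{7/2},\qquad n(\alpha,t)=\log_2\frac{N(\alpha,t)}{N(\alpha,t/2)} .\]
For a function $k$ we write $n(k,t)=n(dk,t)$ and $\|k\|_t=N(dk,t)/t$. We call the scale $t$ {\em $\epsilon'$-planar} if $(L-e)/t$ is $\epsilon'$-close to some $P(m_+,m_-)$ with $|m_\pm|\le1$. We call it {\em $\epsilon'$-conical} if we also allow $H^\pm$.

The following compactness will be used repeatedly. Suppose that rescalings at scales $t\to0$ converge, and that $N(\alpha,t)\le1$. After rescaling, $d^*\alpha=O(t^{1/4})$. By (\ref{theta}), $h$ is the sum of a harmonic function and a function bounded in $H^1_0$. The Sobolev inequality and Moser iteration bound the first in $L^\infty_{loc}$ and the second in $L^6$. So a subsequence converges, modulo constants, in $L^2$ on smaller balls and in $C^1$ away from $E$. For harmonic forms the convergence is smooth away from $E$. The limit form is harmonic and the limit of $h$ has locally finite energy. On a cone, the limit of $N^2$ at radius $\varrho<1$ is
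\begin{equation}\label{exp}
\sum A_d\,\varrho^{2d},\qquad A_d\ge0,\quad \sum A_d\le1,\quad d\in\{0,1,7/4\}\cup[2,\infty).
\end{equation}
The same holds for $\bar g$-harmonic functions.

The next lemma is a form of Simon's three annulus lemma.

\begin{lem}\label{three}
For $s\in(0,3/2]$, $s\ne1$, there is an $\epsilon'$ such that at an $\epsilon'$-conical scale $t$, the inequality $n(\alpha,t)\le s$ implies $n(\alpha,t/2)\le s$. The same holds for $\bar g$-harmonic functions.
\end{lem}
{\bf Proof}: Otherwise normalize $N(\alpha,t)=1$ and pass to a limit. It is non-zero because $n(\alpha,t)\le s$. The logarithm of (\ref{exp}) is convex in $\log\varrho$, and strictly so unless only one degree occurs. The two inequalities force this degree to be $s$, which is impossible. Q.E.D.

\medskip
Lemma \ref{three} loses a small power of the scale for functions of degree one. That would allow the two planes to turn slowly through a large angle. The next lemma removes the loss. Its main step is a planar maximum principle argument of Rad\'o-Kneser type (compare \cite{AN}).

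\begin{lem}\label{slope}
There are constants $\sigma,\epsilon',C$ with the following property. Suppose that $R/r$ is a power of $2$ and all scales in $[r,R]$ are $\epsilon'$-planar. Let $j(k)$ be the difference of the means of $k$ over $B_r\cap\{y>0\}$ and $B_r\cap\{y<0\}$.

Then there are harmonic functions $\gamma$ on $B_R$ with $n(\gamma,R)\le\sigma$. Each of them has $j(\gamma)\neq0$, and for any $k$ with bounded Laplacian the number $\nu=j(k)/j(\gamma)$ satisfies
\[ \|k-\nu\gamma\|_r\le C\|k\|_R,\qquad \|\nu\gamma\|_r\le C|j(k)|/r .\]
\end{lem}
{\bf Proof}: We use only scales $2^ir$. We take $\sigma<\kappa$ small and then $\epsilon'$ much smaller, and $o(1)$ denotes quantities which tend to zero with $\sigma$.

{\em Step 1.} A logarithmic cutoff of ${\rm sign}\,y$ has arbitrarily small energy at the scale $R$, because a line has zero capacity in $\R^3$. The harmonic function with the same boundary values is $L^2$-close to it. This gives $\gamma$, and in the same way a $\bar g$-harmonic function $\bar\gamma$. By Lemma \ref{three}, $n(\gamma,t)\le\sigma$ at every scale. So by (\ref{exp}), at every scale $\gamma$ is a constant plus a multiple of ${\rm sign}\,y+o(1)$, and so is $\bar\gamma$. This proves the second inequality.

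If $j(k)=0$, then (\ref{exp}) gives $n(k,r)>1-\sigma$. By Lemma \ref{three},
\begin{equation}\label{weak}
n(k,t)>1-\sigma\quad\hbox{and}\quad \|k\|_t\le(R/t)^\sigma\|k\|_R\qquad (r\le t\le R).
\end{equation}
For general $k$ we apply this to $k-\nu\gamma$. Since $n(\gamma,R)\le\sigma$, we get $\|\nu\gamma\|_R\le C\|k\|_R$. So it remains to prove $\|k\|_r\le C\|k\|_R$ when $j(k)=0$.

{\em Step 2.} Let $|k|_*=\|k-\nu\bar\gamma\|_r$ with $\nu=j(k)/j(\bar\gamma)$, where we omit the last term of $N$. This is a seminorm, and $|k|_*\le C\|k\|_r$. Let $k_T$ be the $\bar g$-harmonic function on $B_T$ with the boundary values of $k$. The energy estimate gives
\begin{equation}\label{repl}
T^{-5/2}\|k-k_T\|_{L^2(B_T)}\le CT^\kappa\|k\|_{2T}.
\end{equation}
Let $A(T)$ be the supremum of $|k|_*$ over $\bar g$-harmonic functions with $\|k\|_T\le1$. Clearly $A(T)\le C$ for $T\le1000r$. We claim that
\begin{equation}\label{claim}
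A(T)\le C|x_T|_*\qquad(1000r\le T\le R/2).
\end{equation}

Assume $x(e)=0$. Let $k$ be $\bar g$-harmonic with $\|k\|_T\le\sigma$, and put $H=x_T+k-\nu\bar\gamma$ with $j(H)=0$. By (\ref{weak}), $n(H,T)>1-\sigma$, which forces $\|\nu\bar\gamma\|_T=o(1)$. Thus $\|H-x\|_T=o(1)$ and $n(H,T)\le1+o(1)$. By Lemma \ref{three}, $n(H,r)\le1+o(1)$. Subtract from $H$ its mean on $B_r$. By (\ref{exp}), up to a relative error $o(1)$ it then equals $p_\pm x$ on the two halves of $B_r$. Here $p_\pm$ are the least squares slopes, which are affine functions of $k$ and are not both zero.

We show that $p_++2p_-$ and $2p_++p_-$ do not vanish. Suppose that one of them does. Replace $H$ by its $\theta$-average. This is $\bar g$-harmonic, so as a function of $(x,y)$ it obeys the maximum principle on the rectangles $D_t=\{|x|\le t,\ |y|\le t^2\}$, $t\le T/10$. Fix a small $\vartheta$, independent of $\sigma$. On the four arcs $(\pm t,\pm t^2)$, $\vartheta r\le t\le r/10$, the signs of $H$ alternate. By Moser's estimate, at the outer ends of the arcs $|H|$ exceeds its supremum on $D_{\vartheta r}$. By the maximum principle each arc continues to $\partial D_{T/10}$, avoiding $D_{\vartheta r}$, without a change of sign.

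On the other hand $H=x+{\rm const}+o(T)$ on $D_{T/10}$, with the corresponding $C^1$ estimate on the horizontal sides. The constant is at most $r+o(T)$ in size, because $H$ has a zero in $D_r$. So $\{H>0\}$ and $\{H<0\}$ each meet $\partial D_{T/10}$ in one arc. We obtain two disjoint paths outside $D_{\vartheta r}$ which join its two pairs of opposite corners. This is impossible in the plane.

An affine function with no zero on a ball is at most twice its central value in size. Hence $|p_+|+|p_-|$ is at most a constant times its value for $k=0$. So $|x_T+k|_*\le C|x_T|_*$, which gives (\ref{claim}).

{\em Step 3.} Write $k-k_T$ as $k-k_r$ plus the sum of the differences $k_t-k_{2t}$. By (\ref{repl}),
\[ |k-k_T|_*\le Cr^\kappa\|k\|_{2r}+C\sum_{r\le t<T}A(t)\,t^\kappa\|k\|_{4t}. \]
For $k=x$, together with (\ref{claim}), this gives $A(T)\le C+C\sum_{t<T}t^\kappa A(t)$. So $A(T)\le C$ by Gronwall's inequality. Now let $j(k)=0$. By (\ref{weak}) and $\sigma<\kappa$, the sum for $T=R/2$ is at most $C\|k\|_R$. Also $|k_{R/2}|_*\le C\|k\|_R$. Hence $|k|_*\le C\|k\|_R$, and so $\|k\|_r\le C\|k\|_R$. Q.E.D.

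\subsection{A priori estimates for the tori}

\begin{lem}\label{improve}
We can choose $\epsilon$ and $R_1$ so that every admissible torus which is near enough satisfies

(A1$'$) $|\mu-a|<\frac12\rho^{2+2\kappa}$ for $\rho\le R_1$;

(A2$'$) if $r\le R_1$ and $\Theta(e,r)\ge2-\epsilon$, then $(L-e)/r$ is within $\eta/2$ of $P$.

\noindent
The smooth product fibers near $L_*$ satisfy these too. The only cones among the limits are $P$ and $H^\pm$.
\end{lem}
{\bf Proof}: For the product structure, $a$ is the imaginary part of a holomorphic period, so it is a smooth function on $U$. The fibers of $f$ blow up at $o$ to the conics $v+i\mu={\rm const}$. Hence $a=\mu+O(\rho^3)$. So for small $\epsilon$ and $R_1$, both conditions hold with room to spare on $L_*$ and on the nearby product fibers. It remains to exclude failures along a sequence $L_i\to L_*$ at scales $r_i\to0$.

Suppose $\Theta(e_i,r_i)\ge2-\epsilon$. Choose $R_i\ge r_i$ tending to zero so slowly that $(L_i-e_i)/R_i\to P$. Then $\|u\|_{R_i}\to0$. An invariant cycle with density ratio $2$ at all radii $\ge1$ is a cone outside the unit ball. By Lemma \ref{cones} it is a sum of two planes there, and by unique continuation of pseudoholomorphic curves it is so everywhere. By monotonicity and compactness, at every scale in $[r_i,R_i]$ the torus $L_i$ is therefore $\epsilon'$-close to a pair of planes, where $\epsilon'\to0$ with $\epsilon$.

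Decrease the scale $t$ from $R_i$. As long as the slopes are at most $1$, Lemma \ref{slope} with $r=t$ gives
\[ \|u\|_t\le C\|u\|_{R_i}+C|j(u)|/t .\]
The last term tends to zero with $\epsilon'$, since $j(u)=0$ on $P(m_+,m_-)$. So the slopes remain small all the way down to $r_i$. For a small absolute constant $\epsilon$ this proves (A2$'$). If $\Theta(e_i,r_i)\to2$, the same argument shows that the limit is $P$.

Suppose (A1$'$) fails at $p_i$, and rescale by $r_i=\rho(p_i)$. By (A1) and (\ref{curved}), the functions $(\mu-a)/r_i^{2+2\kappa}$ converge on $M-E$ to a non-zero harmonic function bounded by $\rho^{2+2\kappa}$. By (\ref{coord}), $\partial_\theta\zeta=O(\rho^{1+2\kappa})$. So (\ref{lam}) shows that the mean of $\mu-a$ over a $\theta$-circle is $O(\rho^{2+4\kappa})$. Thus the limit function has mean zero on all orbits, contradicting Lemma \ref{liou}. Q.E.D.

\subsection{Harmonic 1-forms have no zeros}

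Let $\HH$ be the 3-dimensional space of harmonic 1-forms on an admissible torus. By McLean's theorem \cite{Mc} it is the tangent space of the moduli space. Let $\HH_0\subset\HH$ be the subspace where $c_0=0$. Consider the condition
\[ (B_K)\qquad |\nabla\alpha|\le K|\alpha|/\rho\quad\hbox{on $L$, for all }\alpha\in\HH .\]
It implies that non-zero elements of $\HH$ have no zeros.

\begin{thm}\label{frame}
There is a $K_0$ such that, for every $K$, an admissible torus which satisfies $(B_K)$ and is near enough satisfies $(B_{K_0})$.
\end{thm}

We first describe a basis of $\HH$ as $L\to L_*$. The Poincar\'e inequality holds on $L$ with a uniform constant. This is clear away from $E$, since $L_*-E$ is connected, and near $E$ it follows by integrating $\psi^2\Delta\rho^2$ by parts.

Let $\alpha_1\in\HH_0$ be cohomologous to $dx$. Since $\Delta x\to0$, the potential of $\alpha_1-dx$ tends to zero in $H^1$. Let $\alpha_2\in\HH_0$ be dual to the torus $\{y=0\}$. Comparison with a logarithmic cutoff shows that $\alpha_2\to0$ in $L^2$. So near $E$ its potential converges to $\frac12{\rm sign}\,y$ plus a constant. Finally extend $d\theta$ to a closed form which is bounded away from $E$, and let $\alpha_0$ be its harmonic representative. By (\ref{theta}) the correction is bounded in $H^1$. So we can arrange that $\alpha_0\to\pm d\phi$ on $L_*-E$.

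From these limits we see that for a small fixed $R_0$, and $e$ close to the singular circle of $L_*$, we have $n(\alpha,t)\le5/4$ for all $\alpha\in\HH$ and $n(\alpha_2,t)\to0$ when $R_0/2\le t\le R_0$.

\begin{lem}\label{growth}
Let $L_i\to L_*$ be admissible and satisfy $(B_K)$. Let $r_i\to0$ and ${\rm dist}(e_i,L_i)\le r_i/4$. Then along a subsequence, for $r_i\le t\le R_0$:

a) $N(\alpha,t)\le C(t/r_i)^{5/4}N(\alpha,r_i)$ for all $\alpha\in\HH_0$;

b) there are $\alpha\in\HH_0$ with $N(\alpha-dx,r_i)=o(r_i)$;

c) there are $\alpha\in\HH$ with $c_0=1$ and $N(\alpha,t)\le C_0(t/r_i)^{5/4}$, where $C_0$ is independent of $K$ and of the sequence.

\noindent
The limits of these forms at the scale $r_i$, normalized by $N(\alpha,r_i)$, are circle-invariant.
\end{lem}
{\bf Proof}: The last statement follows from the others by Lemma \ref{liou}. Indeed the $L^6$ bound and interior estimates give $|h|\le CR^{5/4}(R/\rho)^{1/2}$ in the limit. The proof of c) will not use $(B_K)$, so the uniformity of $C_0$ follows by a diagonal argument.

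Take $\epsilon'$ small enough for Lemmas \ref{three} and \ref{slope} with the exponents used below. Choose $\epsilon_1$ so that $\Theta(e_i,s)\ge2-\epsilon_1$ makes all scales in $[s,R_0]$ $\epsilon'$-planar, decreasing $R_0$ if necessary. Let $s_i\ge r_i$ be the smallest such $s$. Then $s_i\to0$.

{\em The statements hold with $s_i$ in place of $r_i$.} Lemma \ref{three} gives $n\le5/4$ on $\HH$ down to $s_i$, and hence a). Lemma \ref{slope}, applied to the potentials of $\alpha_1-dx$ and $\alpha_2$, gives b). For c), choose $\alpha=\alpha_0-\nu\alpha_2=d\theta+dh$ with $j(h)=0$ at the scale $s_i$. If $N(\alpha,s_i)$ is large, then (\ref{exp}) gives $n(\alpha,s_i)>1/2$. By Lemma \ref{three}, $n(\alpha,t)>1/2$ at all larger dyadic scales. At the top scale this bounds $\nu$, and then $N(\alpha,s_i)$ is bounded after all.

{\em The statements survive a bounded decrease of the scale.} This is clear for b) and c). For a) we need that a non-constant limit potential of growth $R^{5/4}$ is non-constant on a smaller ball meeting $M$. If $M-E$ is connected, this is unique continuation. If $M$ is a translate of $P$, the potential is affine in $x$ on each plane, and the ball meets both planes.

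So we may assume that $s_i/r_i\to\infty$. Let $M$ be the limit at the scale $s_i$. It contains $0$ and has density less than $2$ there. So its tangent cone at $0$ is $H^\pm$, and $M-E$ is connected. A limit at scales much smaller than $s_i$ and much larger than $r_i$ contains $0$ and has density ratios at most $\pi/\sqrt3$, so it is $H^\pm$. Hence for some $\Lambda$, all scales in $[\Lambda r_i,s_i/\Lambda]$ are $\epsilon'$-close to $H^\pm$.

{\em Proof of a).} On $M$ the space $\HH_0$ converges to a 2-dimensional space of invariant exact forms, which contains $dx$ and satisfies $(B_K)$. We claim that each non-zero member $dh$ has $n(h,t)\le9/8$ for arbitrarily small dyadic $t$. If not, $dh$ is not a multiple of $dx$, so $dh\wedge dx$ has no zeros by $(B_K)$. Also $m(t)=\max_{|z|=t}|dh|$ is $O(t^{1/8})$. Choose $t_k\to0$ with $m(t)\le2(t/t_k)^{1/16}m(t_k)$ for $t\le t_k$, and rescale. By $(B_K)$ we get a non-zero invariant harmonic form $dh'$ on $H^\pm-0$ with $|dh'|\le C|z|^{1/16}$ near $0$, and $dh'\wedge dx$ has no zeros. On the quotient of $H^\pm$ we can use $z_3=x+iu$ as a coordinate. The non-constant terms of $h'$ have degree $\ge2$, so they have frequency $\ge2$ in $\arg z_3$. Then $\partial_uh'$ has mean zero on circles, a contradiction.

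By compactness of the unit sphere of this space and Lemma \ref{three}, we can enlarge $\Lambda$ so that $n\le5/4$ on $\HH_0$ at all dyadic scales from $t_1=s_i/\Lambda$ down to a scale $t_2$ comparable to $\Lambda r_i$. This proves a).

{\em Proof of b).} By (\ref{exp}), a function orthogonal to $x$ and $u$ modulo constants on $B_{t_2}$ has $n(\cdot,t_2)>3/2$. No non-zero element of $\HH_0$ has such a potential. So there is an $\alpha\in\HH_0$ for which $\alpha-dx$ has one. By Lemma \ref{three}, $n(\alpha-dx,t)>3/2$ at all dyadic scales between $t_2$ and $t_1$. Let $\alpha'$ be the form given by b) at the scale $s_i$. Since $n(\alpha-\alpha',t_1)\le5/4$, the triangle inequality gives $N(\alpha-dx,t_1)\le CN(\alpha'-dx,t_1)=o(t_1)$. Therefore $N(\alpha-dx,t_2)=o(t_2)$.

{\em Proof of c).} On $H^\pm$ the only term of degree zero in (\ref{exp}) is $c_0^2$. So for $c_0=1$ we have $N(\alpha,t/2)\le\max(C,N(\alpha,t))$ between $t_2$ and $t_1$. Q.E.D.

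\medskip\noindent
{\bf Proof of Theorem \ref{frame}}: Take $L_i\to L_*$ satisfying $(B_K)$ and points $p_i\in L_i$. If $\rho(p_i)\to0$, rescale by $\rho(p_i)$. Identify $\HH$ with the cotangent space at $p_i$. By $(B_K)$ it converges to a 3-dimensional space $\mathcal A$ of harmonic forms on the component of $L_*-E$ or $M-E$ which contains $p=\lim p_i$. Non-zero members of $\mathcal A$ have no zeros. It is enough to bound $\rho|\nabla\alpha|/|\alpha|$ at $p$, for $\alpha\in\mathcal A$, independently of $K$ and of the sequence. There are three cases.

1) {\em The limit is $L_*$.} Then $\mathcal A$ is spanned by $d\phi$, $dx$ and an exact form $dh$, and we may assume $h_\tau>0$. The integral of $h_\tau\,d\phi\,dx$ over a level of $\tau$ is constant. So the $L^1$ norm of $h$ on these levels is $O(1+|\tau|)$. By Green's formula, $\Delta h$ is the difference of two positive measures of equal mass on the two circles. Thus, up to a constant, $h$ is a positive superposition of the functions $\Gamma$ in $\star$.

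We have $|\nabla^2\Gamma|\le C(d_0^{-3}+d_\infty^{-3})$. By $\Z_3$-symmetry the gradient of $\Gamma$ along $\Sigma$ vanishes on the two circles, so $|\Gamma_\phi|\le C\rho^2(d_0^{-3}+d_\infty^{-3})$. Now $\star$ gives $|h_\phi|+\rho^2|\nabla dh|\le Ch_\tau$. For $\alpha=c_1d\phi+c_2dx+c_3dh$ we conclude that $\rho^2|\nabla\alpha|\le C(|c_1|+|c_3|h_\tau)\le C\rho|\alpha|$.

2) {\em The limit is $M$, with $M-E$ connected.} By Lemma \ref{growth}, the limit of $\HH$ normalized by $N$ is spanned by invariant forms $dx$, $dh$ and $\alpha_0'$, where $\alpha_0'(V)=1$. By $(B_K)$ and connectedness these are pointwise independent, so they span $\mathcal A$. The form $\alpha_0'$ is bounded in $C^1$ near $p$ in terms of $C_0$.

We may assume $h_y>0$. By (\ref{harm}), $q=h_y$ satisfies $q_{xx}+(\rho^2q)_{yy}=0$. The coefficients are uniformly controlled near $p$, so Harnack's inequality gives $|\nabla q|\le Cq$. By (\ref{harm}) again, all second derivatives of $h$ in $x,y$ are bounded by $Cq$. This proves the bound for combinations of $dx$ and $dh$. In a general $\alpha$ the coefficient of $\alpha_0'$ is $\alpha(V)$, which is at most $\rho|\alpha|$ in size, and the bound follows.

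3) {\em The limit is a translate of $P$.} We work on the plane through $p$, with cylindrical coordinates $\rho,\theta,x$. By Lemma \ref{growth}, $\mathcal A$ contains $dx$ and $d\theta$. So it is spanned by these and a form $dh$ with $Q=\rho h_\rho>0$. We show that $h$ is invariant, after which the argument of case 2) applies.

Let $\bar Q$ be the $\theta$-average of $Q$. Then $\bar Q/\rho^2$ is a positive harmonic function on $\R^5$ minus a line, where $\rho$ is the distance to the line. Such a function is a constant plus the Newtonian potential of a positive measure on the line. Hence $\bar Q\le CR^3/\rho$. Also $\Delta Q=-2h_{xx}$, so $Q$ is biharmonic. As $Q>0$, interior estimates give $\rho^k|\nabla^kQ|\le C_kR^3/\rho$. So the harmonic function
\[ h_{\theta\theta}=-\rho Q_\rho+\tfrac12\rho^2\Delta Q \]
satisfies the hypotheses of Lemma \ref{liou}, and it vanishes. Q.E.D.

\subsection{The singular fibers and the fibration}

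Choose a tubular neighbourhood of $L_*-E$ whose fibers near $E$ are the levels of $(x,y,\theta)$, with linear coordinates $(u,v,\mu)$. Every near admissible torus is then a section over a fixed $T^3$. By (\ref{coord}) and $\rho^2\ge2|y|$, these maps from $T^3$ are uniformly $C^{1/2}$. Likewise the multivalued primitive $\beta$ of $\lambda|_L$ is uniformly Lipschitz on $T^3$.

The {\em flux} of $L$ is $\xi=(a,b,c)$. Here $c$ is the period of $\lambda$ on the $x$-circle, and $b$ is its period on the third circle, normalized to vanish on $L_*$. By \cite{Mc} the flux is a local coordinate on the moduli space. For the product structure, $b$ is strictly monotone along the level curves of $a$ in $D$. So the flux identifies each side $\pm a\ge0$ of the base with a half-neighbourhood of $\{a=b=0\}$.

The harmonic forms of a product fiber are spanned by $dx$ and the real and imaginary parts of the holomorphic differential. They satisfy $(B_K)$ uniformly, and we fix a $K>K_0$ for which they do so strictly.

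Fix a degree of nearness for which the preceding results hold. Take $\delta$ much smaller, and a structure much closer still to the product. A near admissible torus with $|a|,|b|\le\delta$ is then much nearer than required. Indeed, a SLag cycle in the fiber class for the product structure is also calibrated by $\omega_2\wedge dx$, so it is a fiber, and the flux passes to the limit.

Let $\Phi^+$ be the set of near admissible tori satisfying $(B_K)$, with $0<a<\delta$ and $|b|<\delta$. Nearby SLag tori remain $\Z_3$-invariant, as in \cite[section 3.1]{Go}. So by Lemma \ref{improve} and Theorem \ref{frame}, $\Phi^+$ is open in the moduli space. By Lemma \ref{basic} and $\rho^2\ge a$, the flux is proper from $\Phi^+$ to the convex set $\{0<a<\delta,\ |b|<\delta\}$. Hence it is a trivial covering. The product fibers with $\delta/2\le\max(|a|,|b|)\le\delta$ perturb by the implicit function theorem. We take the sheet which contains them, and do the same for $a<0$. This gives tori $L_\xi$ for all $a\ne0$.

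A {\em wall fiber} is a limit of $L_\xi$ along a sequence with $a\to0$, the structure being fixed. It is a $C^{1/2}$ image of $T^3$. The preimage of $E$ is a union of $\theta$-circles in $\{y=0\}$. The rest is smoothly embedded, connected, and satisfies (A1) and (\ref{coord}), for either choice of $\theta$. Blow-ups of wall fibers tending to $L_*$ are limits in the sense of section 3.1.

We need one more formula. Put $S=-\frac12y\arsinh(v/|y|)$, which is continuous with $|S|\le|v|/2$, and put $G=\beta-S$. By (\ref{lam}),
\begin{equation}\label{G}
\lambda-dS=-u\,dx+\tfrac12\arsinh\frac{v}{|y|}\,dy+\mu\,d\theta+\tfrac12\big(|z_2|^2-|z_1z_2|\big)\,d\arg(z_1z_2).
\end{equation}
For $a\ge0$ the last coefficient is at most $C\min(|\mu|,|z_1z_2|)$ in size.

The next lemma is a singular version of the uniqueness theorem of Thomas and Yau \cite{TY}.

\begin{lem}\label{wall}
If $\delta$ is small enough, two wall fibers with the same $b$ and $c$ coincide.
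\end{lem}
{\bf Proof}: Suppose there is a sequence of distinct pairs $L^1,L^2$ tending to $L_*$. The difference $\beta^1-\beta^2$ is a function on $T^3$. Call $q\in T^3$ {\em close} if both sections are regular at $q$ and their 1-jets, at the scale $\rho$, differ by less than a small fixed constant. At close points put
\[ w=\beta^1-\beta^2+\int\lambda, \]
where the integral is over the fiber segment from $L^1(q)$ to $L^2(q)$. Then $dw$ is an invertible linear function of the displacement $Z$ along this segment. By the homotopy formula, the difference of the pullbacks of $\Im\Omega$ is the differential of a 2-form which is linear in $Z$ and close to $\pm*dw$. So $w$ satisfies a linear elliptic equation without zeroth order term. At the scale $\rho$ this equation tends to the Laplace equation as the two sections approach each other.

Extend $w$ to the remaining points as $G^1-G^2$. By (\ref{G}) and (A1),
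\[ w=G^1-G^2+O(\rho^{2+2\kappa}) \]
near $E$. Let $m=\sup w$, and let $q$ be a limit point of a maximizing sequence. If $q$ were close, the strong maximum principle would give $L^1=L^2$ near $q$, and everywhere by analytic continuation. So $q$ is not close. Hence the value $r$ of $\rho^1+\rho^2+|u^1-u^2|$ at $q$ tends to zero along our sequence.

1) Suppose $r>0$, and rescale by $r$. We get limits $M^1,M^2$ in $\{\mu=0\}$, and $(w-m)/r^2$ converges to a function $\bar w(x,y)\le0$ which vanishes at $q$. By (\ref{G}),
\[ \bar w_x=u^2-u^1,\qquad 2\bar w_y=\arsinh\frac{v^1}{|y|}-\arsinh\frac{v^2}{|y|}. \]
The functions $u^j,v^j$ are continuous, so at the maximum $u^1=u^2$ and $v^1=v^2$. By the choice of $r$ this common point is not in $E$. Near it $v^1-v^2=k\bar w_y$ with $k$ smooth and positive, and (\ref{joyce}) gives $\bar w_{xx}+(k\bar w_y)_y=0$. So $M^1=M^2$ near $q$, and $q$ was close, a contradiction.

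2) Suppose $r=0$. Then both fibers pass through a point $e\in E$ over $q$, and $w(q)=m$. Rescale around $e$ at scales so small that both limits are cones. Each is $P$ or $H^\pm$. On these cones $G=-xu/2-S$. This is zero on $P$, while on $H^+$ and $H^-$ it gives opposite non-zero functions which are odd in $y$. As $\bar w\le0$, the two cones are equal.

So, far enough along the sequence, the point $(x(e),t^2,0)$ is close for all small $t$. The value $\chi(t)$ of $m-w$ there is positive and is $O(t^2)$. Hence there are arbitrarily small $t$ with $\chi(t/2)<\chi(t)/2$. Rescale at such scales. By Harnack's inequality, $(m-w)/\chi(t)$ converges to a positive harmonic function on $P_+(0)-E$ or on $H^\pm-0$. In the first case it is a constant plus the potential of a positive measure on the axis. In the second case it is $A+B/|z|$ with $A,B\ge0$. In both cases it is non-increasing along our ray, a contradiction. Q.E.D.

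\medskip\noindent
{\bf Proof of Theorem \ref{local}}: By Lemma \ref{wall} the two families join to a continuous family across $a=0$. Add the perturbations of the remaining product fibers over $D'\times S^1$. We get cycles $L_\xi$ parametrized by a solid torus. They lie in the region $W$ enclosed by the tori over its boundary. Let $\mathcal Z=\{(\xi,p):p\in L_\xi\}$ and let $ev:\mathcal Z\to W$ be the evaluation map. We must show that $ev$ is bijective. It is then a homeomorphism, by compactness.

{\em Points outside $E$.} Harmonic forms with bounded periods are uniformly bounded away from $E$, by section 3.4. So $\mathcal Z'=ev^{-1}(W-E)$ is an oriented Lipschitz manifold, and $ev:\mathcal Z'\to W-E$ is proper and locally Lipschitz. It has degree one, as one sees near the boundary. For $a\ne0$ it is a local diffeomorphism by $(B_K)$. It preserves orientation there, since it does so on the perturbed product fibers. The set $a=0$ has measure zero. So $ev$ is onto, and almost every point has exactly one preimage.

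Let $\mathcal T(\xi,p)$ be the orthogonal projection onto $T_pL_\xi$, written as a matrix in local coordinates. It is locally Lipschitz on $\mathcal Z'$, and it defines a function $\mathcal T'$ almost everywhere on $W-E$. By $(B_K)$ and the curvature bound, $|d\mathcal T(Y)|\le C|d\,ev(Y)|$ locally, for all tangent vectors $Y$. So for a test 5-form $\psi$,
\[ \Big|\int\mathcal T'\,d\psi\Big|=\Big|\int_{\mathcal Z'}d\mathcal T\wedge ev^*\psi\Big|\le C\int|\psi| .\]
Thus $\mathcal T'$ is a locally Lipschitz field of 3-planes, and by continuity every $L_\xi$ is tangent to it. By uniqueness for ordinary differential equations, two fibers which meet outside $E$ agree near that point, and hence everywhere. Then they have the same flux. So $ev$ is bijective over $W-E$, and we get a continuous fibration map $F$ on $W-E$.

{\em Points of $E$.} For $e\in E$ let $I=\{\xi:e\in L_\xi\}$. This is the intersection of the closures of the sets $F(B-E)$, for small balls $B$ around $e$. So it is non-empty, compact and connected, and it lies in $\{a=0\}$. We show that it is a point.

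Assume $x(e)=u(e)=0$. Fix a small $r$, and then $0<a\ll r^2$. Consider the points $q_1=(r,r^2,0)$, $q_2=(0,r^2,0)$, $q_3=(0,-r^2,0)$ of $T^3$. On the tori with this value of $a$ define
\[ \Psi(b,c)=\big(G(q_1)-G(q_2),\ G(q_2)-G(q_3)\big). \]
By (\ref{coord}) and (\ref{G}), the two components are $-\int u\,dx$ and $\frac12\int\arsinh(v/|y|)\,dy$ along the coordinate segments, up to $O(r^2)$. Also $|u_x|+|v_y|\le C$. So there are constants $\Lambda,\Lambda'$, independent of $r$ and $a$, with the following properties. If $L_\xi$ passes within $r$ of $e$, then $|\Psi|<\Lambda r^2$. If $|\Psi|\le\Lambda r^2$, then $L_\xi$ passes within $\Lambda'r$ of $e$.

Let $L_\xi$ be of the latter kind, and consider a variation $dh\in\HH_0$. Write $N=N(dh,4\Lambda'r)$. By (\ref{G}), the variation of $\Psi$ is $\big(h(q_1)-h(q_2),\,h(q_2)-h(q_3)\big)$ up to an error $O(N|\mu|/r^2)=o(N)$. We claim that its length is at least $N/C$, if $\delta$ and $r$ are small.

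If not, Lemma \ref{growth} gives a non-constant limit potential with equal values at $q_1,q_2,q_3$. If the limit is a translate of $P$, the limit potentials are spanned modulo constants by $x$ and ${\rm sign}\,y$, so this is impossible. Otherwise they are spanned by $x$ and an invariant function $h$, and it suffices to show $h(q_2)\ne h(q_3)$. By $(B_K)$ the Albanese map of $L_\xi$ is a covering which induces an isomorphism on $\pi_1$, so it is injective. Its limit $(x,h,\int\alpha_0')$, with values in $\R^2\times S^1$, is a local diffeomorphism and a limit of injective maps. So it is injective. The last component maps each orbit onto $S^1$, so $(x,h)$ separates orbits. This proves the claim.

By Lemma \ref{growth} a), the variation of $(b,c)$ is at most $CN(dh,R_0)\le Cr^{-5/4}N$. So $\Psi$ is a proper local diffeomorphism over the disc of radius $\Lambda r^2$, and each sheet has diameter at most $Cr^{3/4}$. For small $a$, the translate of $I$ to the level $a$ lies over this disc. It is connected, so it lies in one sheet. Letting $r\to0$ we see that $I$ is a point.

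It remains to describe the fibers. A wall fiber which misses $E$ is a smooth torus satisfying $(B_K)$, so the fibration is a smooth bundle near it. At a singular point, a tangent cone is invariant by (A1) and has density less than $9/4$. It is not a single plane, by the argument of Lemma \ref{basic}. Lemma \ref{cones} finishes the proof. Q.E.D.

\section{Special Lagrangian fibration on a compact threefold}
\subsection{The Hesse pencil}

The pencil spanned by $Z_0^3+Z_1^3+Z_2^3$ and $Z_0Z_1Z_2$ defines a rational elliptic surface with four singular fibers, all of type $I_3$. The group $\Z_3^2$ acts on it by translations by torsion sections. For each singular fiber, one subgroup of order three fixes the three nodes. A complementary subgroup permutes the components and acts freely near the fiber. The quotient of a neighbourhood by the second subgroup is an $I_1$ fibration $U$ with a $\Z_3$-action as in section 3.1.

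Let $Y$ be the complement of a smooth fiber isomorphic to $\C/(\Z+i\Z)$. It is simply connected, since the surface is and a section kills the loop around the deleted fiber. Asymptotically cylindrical metrics on such surfaces were constructed by Hein \cite{He}. We need one which satisfies $\star$, so we use the gluing method of Gross and Wilson.

\begin{lem}\label{alh}
There is a $\Z_3^2$-invariant hyperk\"ahler structure on $Y$, whose second complex structure is the given one, such that the four quotients $U$ satisfy $\star$. It converges exponentially, with all derivatives, to
\[ \omega_1=dx_0\wedge du_0+dx_1\wedge du_1,\qquad \omega_2+i\omega_3=d\zeta_0\wedge d\zeta_1,\qquad\zeta_j=x_j+iu_j .\]
Here $x_0,x_1\in\R/\Z$ are coordinates along the fibers, $u_0>0$ and $u_1\in\R/\ell\Z$ are coordinates on the base, and $\Z_3^2$ translates $x_0,x_1$.
\end{lem}
{\bf Proof}: Let $\Omega_Y$ be a holomorphic 2-form with a simple pole along the deleted fiber. In this proof $\varepsilon$ is the area of a fiber. Away from the singular fibers we have the standard semi-flat solution of $\omega^2=(\Re\Omega_Y)^2$. Near each $I_1$ fiber we have the circle-invariant Ooguri-Vafa solution, which we pull back to the $I_3$ fiber. Both are $\Z_3^2$-invariant. Over a fixed annulus in the base they can be arranged to differ by $i\partial\bar\partial$ of a function which is $O(e^{-c/\varepsilon})$ in every $C^k$. This statement is local over the base and is proved in \cite[sections 3 and 4]{GW2}; see also \cite{CVZ}.

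Average this function over the group and cut it off. We get an invariant K\"ahler form $\omega_\varepsilon$ for which $\omega_\varepsilon^2-(\Re\Omega_Y)^2$ is compactly supported and $O(e^{-c/\varepsilon})$. Adding an exponentially small form from the base makes its integral zero.

Let $t=-\log|w|$ on the end, where $w$ is a coordinate on the base vanishing at the deleted fiber, and extend $t$ boundedly to $Y$. By the explicit form of the two metrics, the following are bounded by powers of $1/\varepsilon$: the curvature and its derivatives, the inverse injectivity radius, and the volumes of $\{t\le1\}$ and of the slabs $\{n\le t\le n+1\}$. Chaining balls gives Poincar\'e inequalities on these sets with constants of the same kind.

Let $\beta$ be a power of $\varepsilon$, and let $|\psi|\le e^{-\beta t}$ have integral zero. Then $\Delta\varphi=\psi$ has a solution whose energy is bounded by a power of $1/\varepsilon$. Let $I_n$ be its energy in $\{t\ge n\}$. Testing against a cutoff of $\varphi$ minus its mean on a slab gives
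\[ I_{n+1}\le\varepsilon^{-N}(I_n-I_{n+1})+(\varepsilon\beta)^{-N}e^{-2\beta n}, \]
with $N$ independent of $\beta$. For $\beta=\varepsilon^{N+1}$ it follows that $e^{2\beta n}I_n$ is bounded by a power of $1/\varepsilon$. By Schauder estimates, so is the norm of $\psi\mapsto i\partial\bar\partial\varphi$ on $e^{-\beta t}C^{k,1/2}$. The error of $\omega_\varepsilon$ is exponentially small, so the contraction principle solves
\[ (\omega_\varepsilon+i\partial\bar\partial\varphi)^2=(\Re\Omega_Y)^2 \]
with $i\partial\bar\partial\varphi$ invariant and $O(e^{-c'/\varepsilon}e^{-\beta t})$. Rescale so that the fibers have area one, and choose the phase of $\Omega_Y$ suitably. This gives the stated asymptotics.

It remains to check $\star$ for small $\varepsilon$. Put $\Lambda=\log(1/\varepsilon)$. The rescaled Ooguri-Vafa metric on $\Sigma$ is a surface of revolution $dr^2+\varrho(r)^2d\phi^2$. Along $\Sigma$ its Gibbons-Hawking potential is a fixed function plus a constant comparable to $\Lambda$. So its diameter, inverse injectivity radius, and curvature derivatives are bounded by powers of $\Lambda$.

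Let $\Gamma^0$ be the function $\Gamma$ for this metric. It is independent of $\phi$, and $Q=\partial_\tau\Gamma^0$ satisfies $(\varrho^{-2}Q_\tau)_\tau+Q_{xx}=0$. Within a distance $\Lambda^{-C}$ of a pole, $Q/\varrho^2$ is comparable to $d^{-3}$, by the expansion of the Green function. Elsewhere on the two circles $Q$ vanishes. So $Q>0$ by the maximum principle. The function $q=Q/\varrho^2$ satisfies
\[ q_{rr}+3\frac{\varrho'}{\varrho}q_r+q_{xx}+2\frac{\varrho''}{\varrho}q=0 .\]
This is a Schr\"odinger equation on $S^4\times S^1$, with metric $dr^2+\varrho^2g_{S^3}+dx^2$, and $q$ is smooth except at the two poles. A Harnack chain gives $q\ge e^{-\Lambda^C}(d_0^{-3}+d_\infty^{-3})$.

The true metric on $\Sigma$ is conformal to this one, $\Z_3$-invariant, and $O(e^{-c'/\varepsilon})$-close to it in $C^k$. Differentiate the Green function along the segment between the two metrics and apply Schauder estimates. This gives
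\[ |\nabla^2(\Gamma-\Gamma^0)|\le e^{-c''/\varepsilon}(d_0^{-3}+d_\infty^{-3}). \]
By $\Z_3$-symmetry the gradient of $\Gamma-\Gamma^0$ along $\Sigma$ vanishes on the two circles. So a bound of the same form holds for $\varrho^{-2}\partial_\tau(\Gamma-\Gamma^0)$. Since $e^{-c''/\varepsilon}\ll e^{-\Lambda^C}$, condition $\star$ follows. Q.E.D.

\subsection{The threefold and its fibration}

{\bf Proof of Theorem \ref{main}}: Fix $Y$ as in Lemma \ref{alh}, and let $E=\C/(\Z+i\ell\Z)$ with coordinate $\zeta_2$. Give $Y\times E$ the product structure of section 3.1. The group $\Z_3^3$ acts on it, the last factor by translating $x_2$. Truncate two copies of $Y\times E$ at $u_0=T+1$ and glue their ends by
\[ (\zeta_0,\zeta_1,\zeta_2)\mapsto(2iT-\zeta_0,\ \zeta_2,\ \zeta_1). \]
This map preserves the asymptotic forms $\omega$ and $\Omega$ and matches the two group actions and the two fibrations. So we get a closed manifold $X$ with a $\Z_3^3$-action and a model fibration. Its base consists of two solid tori glued with meridian and longitude exchanged, so it is $S^3$. The singular fibers lie over eight circles. The fundamental group of each half is that of its factor $E$, which is killed in the other half. So $X$ is simply connected.

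We obtain the Ricci-flat metric by the method of Kovalev \cite{Ko}, in the form used for threefolds in \cite{DY} and \cite{Ta}. Cutting off primitives of the decaying terms gives closed invariant forms $\omega_T,\Omega_T$ on $X$. On $S^1\times X$, with circle coordinate $s$, put
\[ \varphi=ds\wedge\omega_T+\Re\Omega_T,\qquad \psi=\tfrac12\omega_T^2-ds\wedge\Im\Omega_T .\]
These forms are closed. The $G_2$ form $\varphi$ has uniformly bounded geometry, and $*\varphi-\psi$ is exponentially small in $T$, with all derivatives.

We use Joyce's theorem \cite[Theorem 11.6.1]{J3}. Let $t$ be small, and suppose that the injectivity radius is at least $t$, the curvature is at most $t^{-2}$, and
\[ \|*\varphi-\psi\|_{L^2}\le t^4,\qquad \|*\varphi-\psi\|_{C^0}\le t^{1/2},\qquad \|d*\varphi\|_{L^{14}}\le1 .\]
Then there is a torsion-free $G_2$ form $\tilde\varphi$, cohomologous to $\varphi$, with $\|\tilde\varphi-\varphi\|_{C^0}\le Ct^{1/2}$. We take $t=1/T$. The proof solves an elliptic equation by an iteration which commutes with all symmetries of $(\varphi,\psi)$, and it bounds $\nabla(\tilde\varphi-\varphi)$ in $L^{14}$. So $\tilde\varphi$ is invariant under $S^1\times\Z_3^3$. By elliptic regularity and interpolation, $\tilde\varphi-\varphi\to0$ in every $C^k$ as $T\to\infty$.

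The Killing field $\partial_s$ is parallel, because the metric is Ricci-flat and the manifold is compact. So $\tilde\varphi$ induces a $\Z_3^3$-invariant Calabi-Yau structure $(\omega,\Omega)$ on $X$, with $\omega$ a constant multiple of $i_{\partial_s}\tilde\varphi$. After a rescaling and a change of phase, both tending to the identity, we have $[\omega]=[\omega_T]$ and $\Im\Omega$ has integral zero on a fiber. A compact simply connected Calabi-Yau threefold has holonomy $SU(3)$.

Remove from $S^3$ small solid tori around the eight circles. The model fibers over the rest have uniformly bounded geometry, and their harmonic 1-forms are uniformly pointwise independent. They are SLag up to an error which tends to zero, and the classes of $\omega$ and $\Im\Omega$ vanish on them. By the implicit function theorem, for large $T$ each point of this region lies on exactly one SLag torus close to the model fiber through it. These tori form a smooth bundle close to the model one, and hence isomorphic to it.

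Near each of the eight circles, divide by the subgroup of order three which permutes the components of the $I_3$ fiber. For large $T$ the quotient satisfies the hypotheses of Theorem \ref{local}. Pull the resulting fibration back to $X$. The preimage of each parametrizing torus is connected, as it is for the product. So this fills in the missing solid torus with fibers of the required kind. Q.E.D.

\medskip
Remark: Schoen's fiber product of two rational elliptic surfaces is also a union of two copies of $Y\times T^2$. Every orientation preserving diffeomorphism of the cross-section $T^3$ of $Y$ extends over $Y$ (see \cite[section 8.3]{GS}), so $X$ is diffeomorphic to it. The Borcea-Voisin threefold of \cite{Lu} and \cite{Go} is a special Schoen threefold (see \cite{FLXY}).

\end{document}
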